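\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{leftmargin=*,label={\upshape(\arabic*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{organization}{Organization}
\newtheorem*{conventions}{Conventions and notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
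\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\grmod}{grmod}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title{Auslander--Reiten translation and regular components of tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Over a representation-directed algebra, the Auslander--Reiten translation
changes each composition multiplicity of an indecomposable module by at most
one. We prove bounds of this kind for tame algebras, independent of the size
of the module. We deduce that every regular Auslander--Reiten component of a
tame algebra is a stable tube, \(\ZZ A_\infty^\infty\), or \(\ZZ D_\infty\),
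provided that the algebra has a grading in which no loop of its quiver has
degree zero. This covers all tame algebras of finite global dimension and all
positively graded tame algebras. In particular, none of them has a regular
component \(\ZZ A_\infty\). No classification of modules is used. The bounds
come from an inequality for subspace problems, which we prove by counting the
subspaces stable under a generic nilpotent endomorphism.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:introduction}
The representation type of an algebra restricts the shape of its
Auslander--Reiten quiver. For representation-finite algebras over an
algebraically closed field, Enomoto \cite{Eno} recently proved a conjecture of
B{\o}rve, Horiatakis, and Kalck \cite{BHK}, which amounts to a sharp bound on
the number of arrows of this quiver. One ingredient is the inequality
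\begin{equation}\label{eq:directed}
 \bigl|\,[X:S]-[\tau X:S]\,\bigr|\leq1
\end{equation}
for an indecomposable module \(X\) and a simple module \(S\) over a
representation-directed algebra. Ringel and Vossieck attribute it to
v.~H\"ohne \cite[Section~10]{RV}. Enomoto reproves the case he needs by
counting isomorphism classes in a family of modules
\cite[Proposition~4.12 and Lemma~A.1]{Eno}.

For tame algebras, the basic result on \(\tau\) is due to Crawley-Boevey: in
each dimension, all but finitely many indecomposables satisfy
\(\tau X\cong X\) \cite[Theorem~D]{CB}. This does not compare \(X\) with
\(\tau X\) for the remaining modules, which make up all components other than
the homogeneous tubes. Our first result makes this comparison, uniformly in
\(X\).

\begin{theoremA}[= Theorem~\ref{thm:multiplicities}]
Let \(A\) be a tame algebra over an algebraically closed field \(k\). Let
\(S\) be a simple module with projective cover \(P\), and let \(X\) be any
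indecomposable module.
\begin{enumerate}
\item If \(\End_A(P)=k\), then \(\bigl|\,[X:S]-[\tau X:S]\,\bigr|\leq4\).
\item If \(\Ext^1_A(S,S)=0\), then
\(\bigl|\,[\Top X:S]-[\Top\tau^-X:S]\,\bigr|\leq4\).
\end{enumerate}
If \(A\) is \(\ZZ\)-graded and the hypotheses hold in degree zero, then
{\upshape(1)} and {\upshape(2)} hold with the bounds \(4\dim\End_A(P)\) and
\(4+4\dim\Ext_A^1(S,S)\), respectively.
\end{theoremA}

Thus the lengths of \(X\) and \(\tau X\) differ by at most a constant if \(A\)
is tame and either triangular or positively graded
(Corollary~\ref{cor:length}). For string algebras this is visible in the
description of \(\tau\) by hooks and cohooks \cite{BR}.

Our main application concerns regular components, that is, components without
projective and injective modules. Such a component is a stable tube or has the
form \(\ZZ\Delta\) for a quiver \(\Delta\) \cite{HPR,Zha}. Over a connected
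wild hereditary algebra it is always \(\ZZ A_\infty\) \cite{Rin78}. For tame
algebras the possible shapes are known in special classes, such as string
algebras \cite{BR}, blocks of group algebras \cite{Web,Erd}, and cycle-finite
algebras \cite{Sko}. The shapes found there are stable tubes,
\(\ZZ A_\infty^\infty\), and \(\ZZ D_\infty\). As far as we know, it has been
open whether this list is complete, and in particular whether \(\ZZ A_\infty\)
can occur, even for triangular algebras.

We say that a \(\ZZ\)-graded algebra \emph{has no loops in degree zero} if no
graded simple module has a nonzero self-extension of degree zero. An algebra
given by a quiver with relations has such a grading whenever the arrows can be
given integer degrees so that the relations are homogeneous and all loops have
nonzero degree.

\begin{theoremB}[= Theorem~\ref{thm:components}]
Let \(A\) be a tame algebra admitting a \(\ZZ\)-grading with no loops in
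degree zero.
\begin{enumerate}
\item Every regular component of the Auslander--Reiten quiver of \(A\) is a
stable tube, \(\ZZ A_\infty^\infty\), or \(\ZZ D_\infty\).
\item If \(A\) is self-injective, then every infinite component of its stable
Auslander--Reiten quiver has one of these shapes, or is \(\ZZ\Delta\) for a
Euclidean quiver \(\Delta\).
\end{enumerate}
\end{theoremB}

The trivial grading is allowed. Theorem~B therefore applies to every tame
algebra whose quiver has no loops, and hence to every tame algebra of finite
global dimension \cite{Len,Igu}. It also applies to every positively graded
tame algebra. We do not know whether the hypothesis on loops can be removed;
see Remark~\ref{rem:loops}. For other recent work on \(\tau\) over tame
algebras, which we do not use, see \cite{CCWX}.

\medskip\noindent\textbf{Strategy of the proof.}
Suppose that \(\Ext^1_A(S,S)=0\) and \(X\not\cong S\). Write \(X\) as an
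extension
\[
 0\longrightarrow W\longrightarrow X\longrightarrow S\otimes V\longrightarrow0
 \qquad\text{with }\Hom_A(W,S)=0.
\]
Then \(V\) is a subspace of \(H=\Ext^1_A(S,W)\), the algebra \(E=\End_A(W)\)
acts on \(H\), and the number to be bounded in Theorem~A(2) is
\(|\dim H-2\dim V|\). Subspaces of \(H^n\) in different \(\GL_n(E)\)-orbits
give nonisomorphic modules of dimension \(O(n)\). If \(A\) is tame, these
orbits depend on only \(O(n)\) parameters. Theorem~A(2) is then a consequence
of the following statement of linear algebra.

\begin{theoremC}[= Theorem~\ref{thm:subspaces} for one subspace]
Let \(E\) be an algebra, \(H\) a left \(E\)-module, and \(V\subseteq H\) a
subspace such that \(R=\{u\in E:uV\subseteq V\}\) is a local algebra. For
every even \(n\geq2\), the \(\GL_n(E)\)-orbits of half-dimensional subspaces
of \(H^n\) depend on at least
\[
 1+n^2\Bigl(\frac{|\dim H-2\dim V|}{4}-1\Bigr)
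\]
parameters.
\end{theoremC}

The bound does not involve \(\dim R\). This is essential, since indecomposable
modules over tame algebras can have large endomorphism rings. Comparing the
dimensions of the Grassmannian and the group gives nothing in general
(Example~\ref{ex:subspaces}). We count instead the pairs of a nilpotent
element and a subspace stable under it, an idea that goes back to Kac's work
on quivers \cite{Kac}. Take a generic \(n\times n\) matrix \(g\) over
\(\rad R\), and replace the \(g\)-stable subspace \(V^n\) by one with half as
many Jordan blocks of each size as \(H^n\). The resulting gain in dimension is
a sum of squares. By Amitsur's theorem on generic matrices, the numbers being
squared are multiples of \(n/2\), and this gives Theorem~C.

Theorem~A(1) is proved in the same way, using projective presentations. To
exclude a component \(\ZZ A_\infty\), we apply Theorem~A(2) to modules far
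from its boundary. Since the bound does not depend on the module, it forces
the modules along one half of the boundary to have bounded dimension. This
contradicts Crawley-Boevey's theorem.

\begin{organization}
Section~\ref{sec:preliminaries} collects facts on numbers of parameters and
nilpotent operators. Section~\ref{sec:subspaces} proves Theorem~C for several
subspaces at once. Section~\ref{sec:translation} deduces Theorem~A, and
Section~\ref{sec:components} proves Theorem~B.
\end{organization}

\begin{conventions}
The field \(k\) is algebraically closed, of any characteristic. Algebras and
modules are finite-dimensional over \(k\), and \(A\)-modules are right
modules. We put \(\otimes=\otimes_k\) and \(D=\Hom_k(-,k)\). The
Auslander--Reiten translations are \(\tau\) and \(\tau^-\); they vanish on
projectives and injectives, respectively. We refer to \cite{ARS} for their
basic properties. We write \([X:S]\) for composition multiplicity,
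\(\ell(X)\) for length, and \(\Top X=X/\rad X\). An algebra is
\emph{triangular} if its quiver has no oriented cycles.

A grading is a \(\ZZ\)-grading \(A=\bigoplus_dA^{(d)}\). It is \emph{positive}
if \(A^{(0)}\) is semisimple and \(A^{(d)}=0\) for \(d<0\). We write
\(\grmod A\) for the category of graded modules with maps of degree zero,
\(\Hom_{\gr}\) and \(\Ext_{\gr}\) for its Hom and Ext groups, and
\(X\langle i\rangle\) for the shifts of \(X\).
\end{conventions}

\section{Preliminaries on parameters and nilpotent operators}\label{sec:preliminaries}
We first record the two consequences of tameness used in this paper. We then
prove two lemmas on nilpotent operators for use in
Section~\ref{sec:subspaces}.

\subsection{Numbers of parameters over tame algebras}
A \emph{family} of \(A\)-modules over a variety \(Y\) is a collection
\((M_y)_{y\in Y}\) with the following property: \(Y\) is a finite union of
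locally closed subsets, on each of which the elements of \(A\) act on \(M_y\),
in suitable bases, by matrices depending regularly on \(y\). For example, one
obtains families by taking cokernels of maps, or middle terms of extensions,
that depend regularly on \(y\).

\begin{definition}
An algebra is \emph{tame} if, for every \(d\), there are finitely many
families over the affine line that contain all indecomposable modules of
dimension \(d\) up to isomorphism. This includes the representation-finite
algebras.
\end{definition}

\begin{theorem}[{\cite[Theorem~D]{CB}}]\label{thm:cb}
Over a tame algebra there are, in each dimension, only finitely many
isomorphism classes of indecomposable modules \(X\) with \(\tau X\not\cong X\).
\end{theorem}

\begin{definition}
Let an algebraic group \(G\) act on a variety \(Y\), and let \(Y_{(s)}\) be the
locally closed union of the orbits of dimension \(s\). The \emph{number of
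parameters} is
\[
 p(G,Y)=\max\{\dim Y_{(s)}-s:Y_{(s)}\neq\varnothing\}.
\]
\end{definition}
Stabilizers of points of \(Y_{(s)}\) have dimension \(\dim G-s\). Hence
\begin{equation}\label{eq:fixed-points}
 \dim\{(g,y)\in G\times Y:gy=y\}=\dim G+p(G,Y).
\end{equation}

\begin{lemma}\label{lem:tame-parameters}
Let \(G\) act on \(Y\), and let \((M_y)_{y\in Y}\) be a family of
\(A\)-modules of dimension at most \(d\). Suppose that, for every module
\(M\), the set \(\{y:M_y\cong M\}\) lies in finitely many orbits. If \(A\) is
tame, then \(p(G,Y)\leq d\). If \(A\) is representation-finite, then
\(p(G,Y)=0\).
\end{lemma}
\begin{proof}
Let \(A\) be tame. A module of dimension at most \(d\) has at most \(d\)
indecomposable summands. Taking direct sums of one-parameter families, we
obtain a family \((C_b)_{b\in B}\) with \(\dim B\leq d\) that contains all such
modules up to isomorphism. The set
\[
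 Z=\{(y,b)\in Y_{(s)}\times B:M_y\cong C_b\}
\]
is constructible by Chevalley's theorem. It maps onto \(Y_{(s)}\), and its
fibres over \(B\) have dimension at most \(s\) by hypothesis. Thus
\(\dim Y_{(s)}\leq\dim Z\leq s+d\). If \(A\) is representation-finite, then
\(Y\) has only finitely many orbits.
\end{proof}

\subsection{Stable subspaces and generic Jordan types}
The \emph{type} of a nilpotent operator \(g\) is the partition \(\lambda\) with
\[
 \lambda_i=\dim\ker g^i-\dim\ker g^{i-1}.
\]
Thus \(\lambda_i\) is the number of Jordan blocks of size at least \(i\). We
write \(n\lambda\) for the partition \((n\lambda_i)_i\). For a nilpotent
operator \(g\) on \(H\), let \(\Gr_\mu(H,g)\) be the variety of \(g\)-stable
subspaces on which \(g\) has type \(\mu\). The next lemma is the geometric
form of Birkhoff's count of subgroups \cite{Bir}.

\begin{lemma}\label{lem:birkhoff}
Let \(g\) have type \(\lambda\) on \(H\). The variety \(\Gr_\mu(H,g)\) is
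nonempty if \(\mu_i\leq\lambda_i\) for all \(i\). Whenever it is nonempty,
\[
 \dim\Gr_\mu(H,g)=\sum_i\mu_i(\lambda_i-\mu_i).
\]
\end{lemma}
\begin{proof}
Regard \(H\) as a \(k[t]\)-module, and let \(T\) be the nilpotent
\(k[t]\)-module of type \(\mu\). If \(\mu_i\leq\lambda_i\) for all \(i\), then
the \(j\)-th largest block of \(T\) embeds in that of \(H\), so \(T\) embeds
in \(H\). The maps between blocks of sizes \(a\) and \(b\) form a space of
dimension \(\min(a,b)\). Hence \(\dim\Hom_{k[t]}(T,H)=\sum_i\mu_i\lambda_i\)
and \(\dim\Aut T=\sum_i\mu_i^2\). The injective maps \(T\to H\) form an open
subset. Taking images maps it onto \(\Gr_\mu(H,g)\), and the fibres are free
\(\Aut T\)-orbits.
\end{proof}

The following divisibility is a consequence of Amitsur's theorem. It is used
in the same way in the regularity lemma of Ivanyos, Qiao, and Subrahmanyam
\cite{IQS}.

\begin{lemma}\label{lem:amitsur}
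Let \(R\) be an algebra, \(H\) a left \(R\)-module, and \(n\geq1\). There is a
partition \(\lambda\) of \(\dim H\) such that all elements of a dense open
subset of \(\rad R\otimes M_n(k)\) have type \(n\lambda\) on \(H\otimes k^n\).
\end{lemma}
\begin{proof}
Choose a basis \(u_1,\ldots,u_m\) of \(\rad R\). Let \(T_1,\ldots,T_m\) be
\(n\times n\) matrices whose entries are independent variables, and let \(K\)
be the field of rational functions in these variables. By Amitsur's theorem,
the \(k\)-algebra generated by the \(T_a\) lies in a division subring \(F\) of
\(M_n(K)\); see \cite{Ami} or \cite[Section~3.2]{Row}.

Put \(g=\sum_au_a\otimes T_a\). In a basis of \(H\), each power \(g^i\) is a
square matrix with entries in \(F\). Row and column operations over \(F\)
bring it to a diagonal matrix with entries \(0\) and \(1\). Its rank over
\(K\) is therefore divisible by \(n\). Since \(g\) is nilpotent, only finitely
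many powers are nonzero, and their ranks are preserved by all specializations
in a dense open set.
\end{proof}

\section{A lower bound for the number of parameters of a subspace problem}\label{sec:subspaces}
We show that a single indecomposable system of subspaces produces many
parameters, unless the subspaces are nearly half-dimensional. We allow several
subspaces because a graded simple module has to be treated together with its
shifts.

\begin{setting}\label{set:subspaces}
Let \(E\) be an algebra, let \(H_1,\ldots,H_r\) be left \(E\)-modules, and let
\(V_j\subseteq H_j\) be subspaces. Assume that
\[
 R=\{u\in E:uV_j\subseteq V_j\text{ for all }j\}
\]
is a local algebra, and put
\[
 \delta=\sum_{j=1}^r|\dim H_j-2\dim V_j|.
\]
For even \(n\geq2\), let \(Y_n\) be the product of Grassmannians whose points
are the tuples \(L=(L_j)_j\) of subspaces \(L_j\subseteq H_j^n\) with
\(\dim L_j=\frac n2\dim H_j\). The group \(\GL_n(E)\) acts on \(Y_n\).
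\end{setting}

\begin{theorem}\label{thm:subspaces}
In Setting~\ref{set:subspaces}, for every even \(n\geq2\),
\[
 p(\GL_n(E),Y_n)\geq1+n^2\Bigl(\frac\delta4-1\Bigr).
\]
\end{theorem}
\begin{proof}
Put \(G=\GL_n(E)\) and \(J=\rad R\otimes M_n(k)\). The stabilizer of
\((V_j^n)_j\) in \(G\) is \(G_0=\GL_n(R)\). Since \(R/\rad R=k\), we have
\begin{equation}\label{eq:radical-codimension}
 \dim J=\dim G_0-n^2.
\end{equation}
Apply Lemma~\ref{lem:amitsur} to the \(R\)-modules \(H_j\) and \(V_j\). It
gives partitions \(\lambda^j\) of \(\dim H_j\) and \(\mu^j\) of \(\dim V_j\),
and a dense open subset \(J^\circ\subseteq J\) whose elements have type
\(n\lambda^j\) on \(H_j^n\) and type \(n\mu^j\) on \(V_j^n\). We divide the
rest of the proof into three steps.

\textbf{Step 1: The conjugates of \(J^\circ\).}
Let \(\cN\) be the image of
\[
 \pi:G\times J^\circ\longrightarrow E\otimes M_n(k),\qquad
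 (h,g)\longmapsto hgh^{-1}.
\]
It is constructible. Each \(x\in\cN\) is nilpotent and has type \(n\lambda^j\)
on \(H_j^n\). If \(x=hgh^{-1}\), then \(hV_j^n\) is \(x\)-stable of type
\(n\mu^j\). We thus have a morphism
\[
 \pi^{-1}(x)\longrightarrow\prod_j\Gr_{n\mu^j}(H_j^n,x),\qquad
 (h,g)\longmapsto(hV_j^n)_j.
\]
On a fibre of this morphism, \(h\) lies in a single coset of \(G_0\), and
\(g=h^{-1}xh\) is determined by \(h\). Lemma~\ref{lem:birkhoff} gives
\[
 \dim\pi^{-1}(x)\leq\dim G_0+n^2\sum_{i,j}\mu_i^j(\lambda_i^j-\mu_i^j).
\]
Together with \eqref{eq:radical-codimension}, this yields
\begin{equation}\label{eq:conjugates}
 \dim\cN\geq\dim G-n^2-n^2\sum_{i,j}\mu_i^j(\lambda_i^j-\mu_i^j).
\end{equation}

\textbf{Step 2: Half-dimensional stable subspaces.}
Since \(n\) is even, \(\nu^j=\frac n2\lambda^j\) is a partition of
\(\frac n2\dim H_j\). Consider the constructible set
\[
 Z=\Bigl\{(x,L)\in\cN\times Y_n:L\in\prod_j\Gr_{\nu^j}(H_j^n,x)\Bigr\}.
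\]
By Lemma~\ref{lem:birkhoff}, every fibre of \(Z\to\cN\) is nonempty of
dimension \(\frac{n^2}4\sum_{i,j}(\lambda_i^j)^2\). Adding this to
\eqref{eq:conjugates} and completing the square gives
\[
 \dim Z\geq\dim G-n^2+\frac{n^2}4\sum_{i,j}(\lambda_i^j-2\mu_i^j)^2.
\]
For \(c\in k^\times\) and \((x,L)\in Z\), the element \(c+x\) belongs to \(G\)
and fixes \(L\). It determines \(c\) and \(x\), because \(x\) is nilpotent. By
\eqref{eq:fixed-points},
\begin{equation}\label{eq:squares}
 p(G,Y_n)\geq1+\dim Z-\dim G
 \geq1-n^2+\frac{n^2}4\sum_{i,j}(\lambda_i^j-2\mu_i^j)^2.
\end{equation}

\textbf{Step 3: Integrality.}
The numbers \(\lambda_i^j-2\mu_i^j\) are integers. Hence, for each \(j\),
\[
 \sum_i(\lambda_i^j-2\mu_i^j)^2\geq\sum_i|\lambda_i^j-2\mu_i^j|
 \geq|\dim H_j-2\dim V_j|.
\]
Substituting this in \eqref{eq:squares} proves the theorem.
\end{proof}

The following example compares the theorem with the elementary bound
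\(\dim Y_n-\dim\GL_n(E)+1\).
\begin{example}\label{ex:subspaces}
Let \(E=k\), \(H_j=k\), and \(V_j=0\). Then \(\delta=r\), and \(Y_n\)
parametrizes \(r\) half-dimensional subspaces of \(k^n\). The two bounds agree.

Now let \(r=1\), \(H_1=k^d\), and \(V_1=0\), and let \(E\) be the algebra of
upper triangular \(d\times d\) matrices with constant diagonal. Then
\(\delta=d\), whereas
\[
 \dim Y_n-\dim\GL_n(E)=n^2\Bigl(\frac{d^2}4-1-\frac{d(d-1)}2\Bigr)<0.
\]
The parameters predicted by Theorem~\ref{thm:subspaces} can still be seen
directly. A subspace of \(H_1^n\) induces a subspace in each of the \(d\)
factors \(k^n\) of the standard filtration, and \(\GL_n(E)\) acts on all these
factors through the same copy of \(\GL_n(k)\).
\end{example}

\section{Multiplicities under the Auslander--Reiten translation}\label{sec:translation}
We attach a subspace problem to an indecomposable object of a triangulated
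category. Applying this to modules and to their projective presentations, and
comparing Theorem~\ref{thm:subspaces} with Lemma~\ref{lem:tame-parameters}, we
obtain Theorem~A.

\subsection{The subspace problem of an indecomposable object}
For a simple module, the construction below is the classical reduction used
for one-point extensions \cite[Section~2.5]{Rin84}. For a projective module,
it takes the place of the hammocks of \cite{RV}.

\begin{construction}\label{con:reduction}
Let \(\cT\) be a Hom-finite Krull--Schmidt \(k\)-linear triangulated category.
Let \(N_1,\ldots,N_r\) be objects such that, for all \(i,j\),
\begin{equation}\label{eq:orthogonal}
 \cT(N_i,N_j)=\begin{cases}k&i=j,\\0&i\neq j,\end{cases}\qquad
 \cT(N_i,N_j[1])=0.
\end{equation}
For a tuple \(L=(L_j)_j\) of vector spaces, put
\(N(L)=\bigoplus_jN_j\otimes L_j\). Let \(X\) be an indecomposable object not
isomorphic to any \(N_j\) or \(N_j[-1]\). Put \(V_j=D\cT(X,N_j)\), and
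complete the coevaluation map \(c\) to a triangle
\begin{equation}\label{eq:triangle}
 N(V)[-1]\xrightarrow{a}W\longrightarrow X\xrightarrow{c}N(V).
\end{equation}
By \eqref{eq:orthogonal}, the maps \(\cT(c,N_j)\) are bijective. Put
\[
 E=\cT(W,W),\qquad H_j=\cT(N_j[-1],W).
\]
A tuple of subspaces \(L_j\subseteq H_j^n\) gives an evaluation map \(a_L\),
which we complete to a triangle
\begin{equation}\label{eq:cones}
 N(L)[-1]\xrightarrow{a_L}W^n\longrightarrow C_L\xrightarrow{c_L}N(L).
\end{equation}
\end{construction}

\begin{proposition}\label{prop:reduction}
In Construction~\ref{con:reduction}, the following hold.
\begin{enumerate}
\item The map \(a\) identifies \(V_j\) with a subspace of \(H_j\), and
\[
 \dim H_j-2\dim V_j=\dim\cT(N_j,X[1])-\dim\cT(X,N_j).
\]
\item The algebra \(R=\{u\in E:uV_j\subseteq V_j\text{ for all }j\}\) is local.
\item If \(C_L\cong C_{L'}\), then \(L'=uL\) for some \(u\in\GL_n(E)\).
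\end{enumerate}
\end{proposition}
\begin{proof}
Apply \(\cT(-,N_j)\) to \eqref{eq:triangle}. Since \(\cT(c,N_j)\) is
surjective and \(\cT(N(V)[-1],N_j)=0\), we get
\begin{equation}\label{eq:no-maps}
 \cT(W,N_j)=0.
\end{equation}
Since \(\cT(c,N_j)\) is injective, every map \(s:W\to N_j[-1]\) satisfies
\(sa=0\), and hence factors through \(X\). As \(X\) is indecomposable and
\(X\not\cong N_j[-1]\), the map \(s\) is not a retraction. Thus no \(N_j[-1]\)
is a direct summand of \(W\). By \eqref{eq:orthogonal}, it follows that
\begin{equation}\label{eq:no-composites}
 \text{every composite }N_i[-1]\to W\to N_j[-1]\text{ is zero.}
\end{equation}

(1) Applying \(\cT(N_j[-1],-)\) to \eqref{eq:triangle} gives an exact sequence
\[
 \cT(N_j,X)\longrightarrow V_j\longrightarrow H_j\longrightarrow
 \cT(N_j,X[1])\longrightarrow0.
\]
If its first map were nonzero, some composite \(N_j\to X\to N_j\) would be
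nonzero, hence invertible. This is impossible because \(X\not\cong N_j\). Both
assertions follow.

(2) We have \(W\neq0\), since otherwise \(X\cong N(V)\) would be one of the
\(N_j\). It suffices to show that \(R\) has no idempotents other than \(0\)
and \(1\). Such an idempotent would decompose \(a\) as a direct sum of two
maps \(N(V')[-1]\to W'\) and \(N(V'')[-1]\to W''\) with \(W',W''\neq0\). The
sum of their cones is the indecomposable \(X\), so one of the two maps is an
isomorphism. Then some \(N_j[-1]\) is a summand of \(W\), a contradiction.

(3) Apply \(\cT(-,N_j)\) to \eqref{eq:cones}. The map \(\cT(c_L,N_j)\) is
surjective by \eqref{eq:no-maps} and injective by \eqref{eq:no-composites},
and the same holds for \(L'\). An isomorphism \(\varphi:C_L\to C_{L'}\)
therefore induces an isomorphism \(v:N(L)\to N(L')\) with
\(vc_L=c_{L'}\varphi\). Complete \(\varphi\) and \(v\) to an isomorphism of
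triangles. This gives \(u\in\Aut(W^n)=\GL_n(E)\) with \(ua_L=a_{L'}v[-1]\).
Applying \(\cT(N_j[-1],-)\) and taking images shows that \(uL_j=L'_j\).
\end{proof}

\subsection{Bounds for graded modules}
We use the following results of Gordon and Green on a graded algebra
\cite[Sections~3 and~4]{GG}. Simple and projective modules have graded lifts.
A graded module is indecomposable exactly when its underlying module is, and
any two graded lifts of an indecomposable module are isomorphic up to shift.
In particular, a module has only finitely many graded lifts, up to
isomorphism, that are supported in a given finite set of degrees.

A graded module \(X\) has a minimal projective presentation
\(X^{-1}\to X^0\) in \(\grmod A\). We grade \(\tau X\) as the kernel of
\(\nu X^{-1}\to\nu X^0\), where \(\nu\) is the Nakayama functor. With the
trivial grading, the next theorem is a statement about arbitrary modules over
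an arbitrary tame algebra.

\begin{theorem}\label{thm:graded}
Let \(A\) be a tame graded algebra and \(X\) an indecomposable graded module.
\begin{enumerate}
\item Let \(P_1,\ldots,P_r\) be graded projective modules with
\(\End_{\gr}(P_j)=k\) and \(\Hom_{\gr}(P_i,P_j)=0\) for \(i\neq j\). Then
\[
 \sum_j\bigl|\dim\Hom_{\gr}(P_j,X)-\dim\Hom_{\gr}(P_j,\tau X)\bigr|\leq4.
\]
\item Let \(S_1,\ldots,S_r\) be pairwise nonisomorphic graded simple modules
with \(\Ext^1_{\gr}(S_i,S_j)=0\) for all \(i,j\). Then
\[
 \sum_j\bigl|\dim\Ext^1_{\gr}(S_j,X)-\dim\Hom_{\gr}(X,S_j)\bigr|\leq4.
\]
\end{enumerate}
If \(A\) is representation-finite, both sums are at most \(3\).
\end{theorem}
\begin{proof}
If \(X\) is one of the \(P_j\) in (1), or one of the \(S_j\) in (2), the sum is
one. We exclude these cases and apply Construction~\ref{con:reduction} in the
bounded derived category \(\cT\) of \(\grmod A\). By
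Proposition~\ref{prop:reduction}, this puts us in
Setting~\ref{set:subspaces}. In each case we show that \(\delta\) is the sum in
the statement, and we find a family \((M_L)_{L\in Y_n}\) of graded modules
such that \(M_L\) determines \(C_L\) up to isomorphism.

\textbf{Case (1).}
Put \(N_j=P_j[1]\), and apply the construction to the indecomposable complex
\(X^\bullet=(X^{-1}\to X^0)\). Since
\(\Hom_{\gr}(P_j,\nu Q)\cong D\Hom_{\gr}(Q,P_j)\) for projective \(Q\), we have
\[
 \cT(N_j,X^\bullet[1])\cong\Hom_{\gr}(P_j,X),\qquad
 \cT(X^\bullet,N_j)\cong D\Hom_{\gr}(P_j,\tau X).
\]
Proposition~\ref{prop:reduction}(1) identifies \(\delta\) with the sum. The
object \(W\) is a complex \(X^{-1}\to W^0\) with
\(W^0=X^0\oplus\bigoplus_jP_j\otimes V_j\), and \(C_L\) is a complex of
projectives
\[
 (X^{-1})^n\oplus\bigoplus_jP_j\otimes L_j\longrightarrow(W^0)^n.
\]
Let \(M_L\) be its cokernel. The complex \(C_L\) is the direct sum of the
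minimal presentation of \(M_L\), a contractible complex, and a shifted
projective \(Q[1]\). Its two terms do not depend on \(L\in Y_n\), up to
isomorphism. By the Krull--Schmidt theorem, \(M_L\) determines \(Q\), and
hence \(C_L\).

\textbf{Case (2).}
Put \(N_j=S_j\), and apply the construction to \(X\).
Proposition~\ref{prop:reduction}(1) again identifies \(\delta\) with the sum.
The coevaluation map is surjective, so \(W\) is a graded module. Thus
\(M_L=C_L\) is a graded module, namely the extension of \(N(L)\) by \(W^n\)
given by the inclusions \(L_j\subseteq\Ext^1_{\gr}(S_j,W^n)\).

In both cases the \(M_L\) form a family, since bases of the \(L_j\) can be
chosen regularly on the standard charts of the Grassmannians. They are
supported in a fixed finite set of degrees, and \(\dim M_L\leq dn\) for a
constant \(d\) independent of \(n\). A given module has only finitely many
graded lifts with this support. By Proposition~\ref{prop:reduction}(3), each
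lift occurs as \(M_L\) for at most one \(\GL_n(E)\)-orbit. Thus
Lemma~\ref{lem:tame-parameters} applies, and with Theorem~\ref{thm:subspaces}
it gives
\[
 1+n^2\Bigl(\frac\delta4-1\Bigr)\leq p(\GL_n(E),Y_n)\leq dn
\]
for all even \(n\). Letting \(n\) grow proves \(\delta\leq4\). If \(A\) is
representation-finite, the middle term is zero, and \(\delta<4\).
\end{proof}

\begin{example}
Both constants in Theorem~\ref{thm:graded} are attained. Let \(A\) be the
trivially graded path algebra of a star with \(r\) leaves, and let \(X\) be the
simple module at the centre. Orient the star so that \(X\) is projective, and
let the \(S_j\) be the simple modules at the leaves. The sum in (2) is then
\(r\). The algebra is representation-finite for \(r=3\) and tame for \(r=4\).
\end{example}

\subsection{Bounds for arbitrary modules}
Modules without a graded lift are handled by Crawley-Boevey's theorem,
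together with a standard argument on torus actions.

\begin{lemma}\label{lem:nongradable}
Let \(A\) be a tame graded algebra. If an indecomposable module \(X\) has no
graded lift, then \(\tau X\cong X\).
\end{lemma}
\begin{proof}
For \(t\in k^\times\), let \(\sigma_t\) be the automorphism of \(A\) acting on
\(A^{(d)}\) by \(t^d\), and let \(X^t\) be the twist of \(X\) by \(\sigma_t\).
Consider the algebraic group
\[
 G=\{(t,\varphi)\in k^\times\times\GL(X):
 \varphi(xa)=\varphi(x)\sigma_t(a)\text{ for all }x\in X,\ a\in A\}.
\]
Its image in \(k^\times\) is \(\{t:X^t\cong X\}\). This is a closed subgroup,
so it is finite or all of \(k^\times\).

Suppose that it is all of \(k^\times\). Then a maximal torus of \(G\) maps onto
\(k^\times\), so \(G\) has a one-parameter subgroup
\(s\mapsto(s^m,\varphi_s)\) with \(m\neq0\). Its weight spaces satisfy
\(X_iA^{(d)}\subseteq X_{i+md}\). Since \(X\) is indecomposable, the weights
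lie in one coset \(i_0+m\ZZ\). Placing \(X_{i_0+mj}\) in degree \(j\) gives a
graded lift, contrary to the hypothesis.

The image is therefore finite, and the modules \(X^t\) lie in infinitely many
isomorphism classes. By Theorem~\ref{thm:cb}, some \(X^t\) satisfies
\(\tau X^t\cong X^t\). Twisting commutes with \(\tau\), so \(\tau X\cong X\).
\end{proof}

\begin{theorem}\label{thm:multiplicities}
Let \(A\) be a tame graded algebra, possibly with the trivial grading. Let
\(S\) be a graded simple module with graded projective cover \(P\), and let
\(X\) be any indecomposable \(A\)-module.
\begin{enumerate}
\item If \(\End_{\gr}(P)=k\), then
\(\bigl|\,[X:S]-[\tau X:S]\,\bigr|\leq4\dim\End_A(P)\).
\item If \(\Ext^1_{\gr}(S,S)=0\), then
\(\bigl|\,[\Top X:S]-[\Top\tau^-X:S]\,\bigr|\leq4+4\dim\Ext_A^1(S,S)\).
\end{enumerate}
\end{theorem}
\begin{proof}
Both differences vanish if \(\tau X\cong X\). By Lemma~\ref{lem:nongradable},
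we may thus assume that \(X\) is graded.

(1) We have \([X:S]=\sum_i\dim\Hom_{\gr}(P\langle i\rangle,X)\), and likewise
for \(\tau X\). Choose a finite interval of integers containing all \(i\) that
contribute to these sums. Call \(i<j\) adjacent if there is a nonzero map of
degree zero between \(P\langle i\rangle\) and \(P\langle j\rangle\), in either
direction. This happens for at most \(m=\dim\End_A(P)-1\) values of \(j-i\).
Going from left to right, we can therefore colour the interval with \(m+1\)
colours so that adjacent integers have different colours.
Theorem~\ref{thm:graded}(1) applies to the shifts of \(P\) of each colour.
Summing over the colours gives the bound \(4(m+1)\).

(2) The module \(\tau^-X\) has no nonzero projective summand, so no nonzero map
\(\tau^-X\to S\) factors through a projective. Auslander--Reiten duality gives
\[
 [\Top\tau^-X:S]=\dim\Ext^1_A(S,X)=\sum_i\dim\Ext^1_{\gr}(S\langle i\rangle,X).
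\]
Also \([\Top X:S]=\sum_i\dim\Hom_{\gr}(X,S\langle i\rangle)\). Now call \(i<j\)
adjacent if there is a nonzero extension of degree zero between
\(S\langle i\rangle\) and \(S\langle j\rangle\), in either direction. This
happens for at most \(m=\dim\Ext^1_A(S,S)\) values of \(j-i\). Colour with
\(m+1\) colours as before, and apply Theorem~\ref{thm:graded}(2).
\end{proof}

\begin{corollary}\label{cor:length}
Let \(A\) be tame and either triangular or positively graded. Let \(t_A\) be
the trace of its Cartan matrix. Then \(|\ell(X)-\ell(\tau X)|\leq4t_A\) for
every indecomposable module \(X\).
\end{corollary}
\begin{proof}
Use the trivial grading in the first case and the given grading in the second.
Every indecomposable graded projective \(P\) then has \(\End_{\gr}(P)=k\). Sum
Theorem~\ref{thm:multiplicities}(1) over the simple modules.
\end{proof}

\section{Regular components of tame algebras}\label{sec:components}
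We now apply Theorem~\ref{thm:multiplicities}(2) to the length of the top,
which is additive on almost all almost split sequences. We first exclude
\(\ZZ A_\infty\), and then determine the remaining shapes.

\begin{setting}\label{set:components}
Let \(A\) be a tame graded algebra with no loops in degree zero. Put
\[
 f(X)=\ell(\Top X)=\sum_S\dim\Hom_A(X,S),\qquad
 b=\sum_S\bigl(4+4\dim\Ext^1_A(S,S)\bigr),
\]
where \(S\) runs over the simple modules up to isomorphism. For every
indecomposable \(X\), Theorem~\ref{thm:multiplicities}(2) and the projective
cover of \(X\) give
\begin{equation}\label{eq:top-bound}
 |f(\tau^-X)-f(X)|\leq b,\qquad \dim X\leq f(X)\dim A.
\end{equation}
\end{setting}

Iterating \eqref{eq:top-bound} bounds the growth of all \(\tau\)-orbits.
\begin{corollary}
In Setting~\ref{set:components}, one has
\(\dim\tau^nX\leq(f(X)+b|n|)\dim A\) for every indecomposable \(X\) and every
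\(n\in\ZZ\).
\end{corollary}

\subsection{Components of type \texorpdfstring{\(\ZZ A_\infty\)}{ZA-infinity}}
A \emph{stable component} is a connected component of the quiver obtained from
the Auslander--Reiten quiver by deleting the \(\tau\)-orbits of the projective
and injective modules.

\begin{definition}
A stable component \(\cC\) is \emph{almost regular} if, for all but finitely
many almost split sequences starting in \(\cC\), every indecomposable summand
of the middle term lies in \(\cC\).
\end{definition}

Regular components are almost regular, and so are all stable components of a
self-injective algebra. The functor \(\Hom_A(-,S)\) is exact on every almost
split sequence that does not start at \(S\). Hence \(f\) is additive on all but
finitely many meshes of an almost regular component.

\begin{proposition}\label{prop:no-a-infinity}
In Setting~\ref{set:components}, no almost regular component is isomorphic to
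\(\ZZ A_\infty\).
\end{proposition}
\begin{proof}
Suppose that there is such a component. Label its modules \(X_{i,j}\), for
integers \(i\leq j\), so that \(\tau^-X_{i,j}=X_{i+1,j+1}\) and the meshes are
\[
 X_{i,j}\longrightarrow X_{i,j+1}\oplus X_{i+1,j}\longrightarrow X_{i+1,j+1},
\]
where \(X_{i+1,i}=0\). After shifting the labels, we may assume that \(f\) is
additive on all meshes with \(i\geq0\). Induction on \(j-i\) gives
\[
 f(X_{i,j})=\sum_{t=i}^jf(X_{t,t})\qquad(0\leq i\leq j).
\]
Applying \eqref{eq:top-bound} to \(X_{0,j}\), we obtain for every \(j\geq0\)
\[
 f(X_{j+1,j+1})-f(X_{0,0})=f(\tau^-X_{0,j})-f(X_{0,j})\leq b.
\]
Thus the modules \(X_{j,j}\) with \(j\geq0\) have bounded dimension. They are
pairwise nonisomorphic, and none is fixed by \(\tau\). This contradicts
Theorem~\ref{thm:cb}.
\end{proof}

\subsection{The remaining shapes}
We use the structure theorem for stable components. Its first part is due to
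Happel, Preiser, and Ringel, and its second part to Zhang.

\begin{theorem}[{\cite{HPR,Zha}; see also \cite{Liu}}]\label{thm:stable}
An infinite stable component containing a \(\tau\)-periodic module is a stable
tube. A stable component without \(\tau\)-periodic modules is isomorphic to
\(\ZZ\Delta\) for a connected locally finite quiver \(\Delta\) without oriented
cycles.
\end{theorem}

The last step of the next proof is the argument with additive functions of
\cite{HPR}.

\begin{lemma}\label{lem:graphs}
In Setting~\ref{set:components}, let \(\ZZ\Delta\) be an almost regular
component, with \(\Delta\) as in Theorem~\ref{thm:stable}. Then the underlying
graph of \(\Delta\) is Euclidean, \(A_\infty\), \(A_\infty^\infty\), or
\(D_\infty\). If the component is regular, the graph is not Euclidean.
\end{lemma}
\begin{proof}
Let \((X_i)_i\) be the modules on one copy of \(\Delta\), and put
\(a_i(n)=f(\tau^{-n}X_i)\). For fixed \(i\), Theorem~\ref{thm:cb} and
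\eqref{eq:top-bound} show that \(a_i(n)\to\infty\) as \(n\to\infty\). For large
\(n\), additivity of \(f\) gives
\begin{equation}\label{eq:mesh}
 a_i(n)+a_i(n+1)=\sum_{i\to j}a_j(n)+\sum_{j\to i}a_j(n+1).
\end{equation}
Write \(\sum_{j\sim i}\) for the sum over the edges at \(i\). By
\eqref{eq:top-bound},
\[
 2a_i(n)=\sum_{j\sim i}a_j(n)+O(1)\qquad(n\to\infty).
\]
Fix a vertex \(0\). By induction on the distance from \(0\), each sequence
\(a_i(n)/a_0(n)\) is bounded. Since \(\Delta\) is countable, these sequences
converge along a common subsequence. Their limits \(h_i\geq0\) satisfy
\(h_0=1\) and
\begin{equation}\label{eq:additive}
 2h_i=\sum_{j\sim i}h_j.
\end{equation}
Connectedness implies that all \(h_i\) are positive. In particular, \(\Delta\)
is not Dynkin, since a Dynkin graph has an invertible Cartan matrix.

Suppose that \(\Delta\) contains a Euclidean subgraph \(\Delta'\), not
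necessarily full, and let \((d_i)\) be a positive null vector of the Cartan
matrix of \(\Delta'\). Multiply \eqref{eq:additive} by \(d_i\) and sum over the
vertices of \(\Delta'\). The edges of \(\Delta'\) already account for the whole
left side. Hence no other edge meets \(\Delta'\), and \(\Delta=\Delta'\). A
connected graph that is not Dynkin and has no Euclidean subgraph is
\(A_\infty\), \(A_\infty^\infty\), or \(D_\infty\). This proves the first
assertion.

Finally, suppose that the component is regular and \(\Delta\) is Euclidean.
The vectors \(x(n)=(\dim\tau^{-n}X_i)_i\) satisfy the recursion
\eqref{eq:mesh} for all \(n\in\ZZ\). Thus \(x(n)=\Phi^nx(0)\) for a Coxeter
transformation \(\Phi\) of \(\Delta\). One has \((\Phi^m-1)^2=0\) for some
\(m\geq1\) \cite[Section~1]{DR}, so \(x(mn)\) is an affine function of
\(n\in\ZZ\). Its entries are positive, so it is constant. This contradicts
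Theorem~\ref{thm:cb}.
\end{proof}

\begin{theorem}\label{thm:components}
Let \(A\) be a tame algebra admitting a \(\ZZ\)-grading with no loops in
degree zero.
\begin{enumerate}
\item Every regular component of the Auslander--Reiten quiver of \(A\) is a
stable tube, \(\ZZ A_\infty^\infty\), or \(\ZZ D_\infty\).
\item If \(A\) is self-injective, then every infinite stable component has one
of these shapes, or is \(\ZZ\Delta\) for a Euclidean quiver \(\Delta\).
\end{enumerate}
\end{theorem}
\begin{proof}
By Auslander's theorem, a finite component of the Auslander--Reiten quiver
contains all indecomposable modules of a block
\cite[VII, Theorem~2.1]{ARS}. Hence regular components are infinite. In both
parts we therefore have an infinite almost regular component. By
Theorem~\ref{thm:stable}, it is a stable tube or has the form \(\ZZ\Delta\).
Lemma~\ref{lem:graphs} lists the possible graphs \(\Delta\), and
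Proposition~\ref{prop:no-a-infinity} removes \(A_\infty\) from the list.
\end{proof}

Over a string algebra, the irreducible maps in a component
\(\ZZ A_\infty^\infty\) add or remove pieces of bounded length \cite{BR}.
Corollary~\ref{cor:length} shows that this is a general feature.

\begin{corollary}
Let \(A\) be tame and either triangular or positively graded. For every arrow
\(X\to Y\) in a regular component \(\ZZ A_\infty^\infty\), one has
\(|\ell(X)-\ell(Y)|\leq4t_A\).
\end{corollary}
\begin{proof}
Label the modules \(X_{i,j}\), for \((i,j)\in\ZZ^2\), so that each arrow
increases one index by one and \(\tau^-X_{i,j}=X_{i+1,j+1}\). By additivity of
length, \(u_i=\ell(X_{i+1,j})-\ell(X_{i,j})\) is independent of \(j\), and
\(v_j=\ell(X_{i,j+1})-\ell(X_{i,j})\) is independent of \(i\).
Corollary~\ref{cor:length} gives \(|u_i+v_j|\leq4t_A\) for all \(i,j\). Since
lengths are positive integers, some \(v_j\) is nonnegative and some \(v_j\) is
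nonpositive. Hence \(|u_i|\leq4t_A\) for all \(i\), and symmetrically for the
\(v_j\).
\end{proof}

\begin{remark}\label{rem:loops}
The hypothesis on loops enters through condition \eqref{eq:orthogonal}. At a
vertex with a loop, the simple module has self-extensions and its projective
cover has nonscalar endomorphisms, so neither satisfies this condition. We do
not know whether Theorem~\ref{thm:components} holds when no grading moves the
loops out of degree zero. For an arbitrary tame algebra, the proof of
Proposition~\ref{prop:no-a-infinity} still applies to each simple module \(S\)
without self-extensions. It shows that \([\Top\tau^{-n}X:S]\) stays bounded as
\(n\to\infty\), for \(X\) on the boundary of a regular component
\(\ZZ A_\infty\).
\end{remark}

\end{document}
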